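\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\im}{Im}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
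\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bP}{\mathbf{P}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Subspace theorems for differentially algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\ldots,f_m$ be power series that satisfy algebraic differential equations and are linearly independent over $\C(z)$. Kolchin's problem, in the form suggested by Schmidt's subspace theorem, asks whether a linear combination of the $f_i$ with polynomial coefficients of degree $n$ always vanishes to order at most $(m+o(1))n$. This is known for linear equations. We prove it for all tuples from the differential field generated by the automorphic forms of all lattices in $\PSL_2(\R)$. This gives the optimal constant in the multiplicity estimate for Ramanujan's functions, when the degree in these functions is fixed. For arbitrary equations, we show that all exceptions to the bound satisfy a single algebraic differential equation.
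\end{abstract}
\maketitle

%------------------------------------------------------------------------------%
\section{Introduction}
%------------------------------------------------------------------------------%
Let $E_2,E_4,E_6\in\Z[[q]]$ be the Eisenstein series with constant term $1$. They satisfy Ramanujan's system
\[
12q\frac{dE_2}{dq}\ =\ E_2^2-E_4,\qquad 3q\frac{dE_4}{dq}\ =\ E_2E_4-E_6,\qquad 2q\frac{dE_6}{dq}\ =\ E_2E_6-E_4^2,
\]
and they are algebraically independent over $\C(q)$~\cite{Ma69}. Consider the nonzero polynomials $A(q,X_1,X_2,X_3)$ of degree at most $n$ in $q$ and at most $d$ in each $X_i$, where $n,d\geq1$. By linear algebra, $A(q,E_2,E_4,E_6)$ can be made to vanish at $q=0$ to order at least $(d+1)^3(n+1)-1$. Nesterenko proved that the order never exceeds $2\cdot10^{45}d^3n$~\cite{Ne96}. Which constant is the true one?

This is an instance of a general question. Call a tuple $(f_1,\ldots,f_m)$ of Laurent series in $z$ \textbf{asymptotically normal} if for each $\epsilon>0$ there is $C$ such that
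\[
\ord(p_1f_1+\cdots+p_mf_m)\ \leq\ (m+\epsilon)\max_i\deg p_i+C
\]
for all $p_1,\ldots,p_m\in\C[z]$, not all zero. The constant $m$ cannot be lowered. For a pair $(1,u)$, the condition says that $u$ satisfies the analogue of Roth's theorem, and for longer tuples it is the analogue of Schmidt's theorem on linear forms~\cite{Sc80}. Kolchin proved a Liouville theorem for solutions of algebraic differential equations and asked for an improvement in the manner of Roth~\cite{Ko59}. The strong form of his problem is whether all differentially algebraic tuples that are linearly independent over $\C(z)$ are asymptotically normal. Uchiyama proved Roth's theorem for algebraic functions~\cite{Uc61}. The problem was solved for solutions of linear equations by D.~V.~and G.~V.~Chudnovsky~\cite{CC83} and by Osgood~\cite{Os85}; see~\cite[Section~3.2]{CDT24} for its history. Their proofs use Wronskians and the fact that the solutions of a linear equation form a vector space. They do not apply to the following functions, all of which have natural boundaries.
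\begin{enumerate}
\item The $q$-expansions of nonconstant modular and quasimodular forms, such as $E_2$, $E_4$, $E_6$, the function $j$, and the theta series $\sum_{k\in\Z}q^{k^2}$.
\item The general solution of Chazy's equation $y'''=2yy''-3(y')^2$. It is obtained from $\pi iE_2(e^{2\pi i\tau})$ by a M\"obius change of the variable $\tau$ and a transformation of $y$ with rational coefficients~\cite{CO96}.
\item The nonconstant automorphic functions of any lattice in $\PSL_2(\R)$, which need not be arithmetic and may be cocompact. These satisfy Schwarzian equations.
\end{enumerate}

We treat these examples together. A \textbf{cusp form of weight $w\in\Q^{>0}$} is a holomorphic function $F$ on the upper half-plane $\HH$ such that $(\im\tau)^w|F(\tau)|$ is bounded and $F^e(d\tau)^{ew}$ is invariant under some lattice in $\PSL_2(\R)$, for some integer $e\geq1$ with $ew\in\Z$. (Our weights are half of the classical ones.) Let $\cA_\tau$ be the differential field generated over $\C(\tau)$ by all cusp forms, for all lattices at once. Let $\cA_q$ be the differential field generated over $\C(q)$, with $q=e^{2\pi i\tau}$, by all cusp forms of period $1$. We view its elements as meromorphic functions on the unit disc $\D$. Meromorphic automorphic forms are quotients of cusp forms, so each example above lies in one of these fields, up to a M\"obius change of variable. Our main result solves Kolchin's problem for both fields.

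\begin{theorem*}
Let $z$ be $q$ or $\tau$, and let $f_1,\ldots,f_m\in\cA_z$ be linearly independent over $\C(z)$. Let $K$ be a compact subset of $\D$ or $\HH$, respectively, and let $\epsilon>0$. Then there is $C$ such that for all $p_1,\ldots,p_m\in\C[z]$, not all zero, the function $p_1f_1+\cdots+p_mf_m$ has at most $(m+\epsilon)\max_i\deg p_i+C$ zeros in $K$, counted with multiplicity. In particular, $(f_1,\ldots,f_m)$ is asymptotically normal at every point.
\end{theorem*}

To our knowledge, the earlier bounds for such tuples are multiplicity estimates like those of Kolchin and Nesterenko, which have a larger constant in place of $m$. For the question in the first paragraph, the theorem gives the bound $((d+1)^3+o(1))n$ for each fixed $d$. Unlike Nesterenko's estimate, ours is neither effective nor uniform in $d$.

The proof takes place at the natural boundary. A linear form of degree $n$ with too many zeros is exponentially small inside the disc. We magnify it by a factor of $n$ at a typical boundary point. In the limit, the polynomials become meromorphic functions on the plane, and by equidistribution of horocycles, the automorphic forms become their translates by a random point of a homogeneous space. We obtain an abnormally good approximation at one scale. The horocycle flow is ergodic and its invariant measure is preserved by dilations, so almost every translate has such approximations at \emph{all} scales. This is ruled out by an argument modeled on Nesterenko's linear independence criterion~\cite{Ne85}.

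We do not solve Kolchin's problem for arbitrary equations. We do prove that it has a positive answer outside of a proper Kolchin closed set. Theorem~\ref{thm:general} gives this for systems of linear forms, and the simplest case reads as follows.

\begin{theorem*}
Let $u\in\C[[z]]$ be differentially algebraic and let $\epsilon>0$. Then there is one nontrivial algebraic differential equation that is satisfied by every $r\in\C(z)$ with $\ord(u-r)\geq(2+\epsilon)\deg r$.
\end{theorem*}

Here we use the classical dimension count of Roth and Schmidt~\cite{Sc80}, applied to differential polynomials. The conclusion is analogous to Demailly's theorem that entire curves in a variety of general type satisfy algebraic differential equations~\cite{De11}.

\subsection{Organization of the paper}
Section~\ref{sec:background} recalls what we need from function theory and homogeneous dynamics. In Section~\ref{sec:forms}, we define forms on a scaling space, which include cusp forms and their derivatives. Section~\ref{sec:halfplane} studies approximation on the half-plane and ends with the gap principle (Proposition~\ref{prop:gap}). Section~\ref{sec:main} carries out the magnification and proves the first theorem above (Corollary~\ref{cor:automorphic}). The second (Corollary~\ref{cor:roth}) is proved in Section~\ref{sec:general}, which can be read independently.

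%------------------------------------------------------------------------------%
\section{Background}\label{sec:background}
%------------------------------------------------------------------------------%
\subsection{Notation and conventions}
We fix $m\geq1$ and let $\T$ be the unit circle. For $m$-tuples $p$ and $f$, we set $p\cdot f\coloneqq\sum_ip_if_i$, and $\|p\|$ is the Euclidean norm. The degree of a tuple of polynomials is the largest degree of an entry. If $g$ is a function or a tuple of functions, meromorphic near the circle $|z|=r$, we set
\[
M_r(g)\ \coloneqq\ \exp\Big(\frac1{2\pi}\int_0^{2\pi}\log\|g(re^{i\theta})\|\,d\theta\Big).
\]
This is multiplicative on functions, and it is nondecreasing in $r$ if $g$ is holomorphic on a disc around $0$.

Let $\cS$ be the space of holomorphic maps from $\HH$ to the closed unit ball of $\C^m$. It is compact and metrizable for locally uniform convergence. Let $\cN$ be the Polish space of Radon measures on $\R$ with the vague topology. For $\nu\in\cN$, we set
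\[
\dens\nu\ \coloneqq\ \limsup_{l\to\infty}\frac{\nu([-l,l])}{2l}.
\]

\subsection{Background on functions in a half-plane}
Let $\cO$ be the ring of holomorphic functions on $\HH$ that are bounded on each half-plane $\im t\geq\delta$ with $\delta>0$. For $g\in\cO$, we set
\[
v(g)\ \coloneqq\ \sup\big\{a\geq0:e^{-iat}g(t)\text{ is bounded on }\im t\geq1\big\}.
\]
If $g\neq0$, then $v(g)$ is the exponent $a$ of the factor $e^{iat}$ in the canonical factorization of $g$ on $\im t>1$. The uniqueness of this factorization gives the following.

\begin{fact}[{\cite[Section~II.5]{Ga07}}]\label{fact:valuation}
The map $v$ is a valuation: $v(g)<\infty$ for $g\neq0$, $v(gh)=v(g)+v(h)$, and $v(g+h)\geq\min\{v(g),v(h)\}$. If $g\neq0$ and $|g|\leq C$ on $\im t\geq1$, then $|g(t)|\leq Ce^{-v(g)(\im t-1)}$ there.
\end{fact}

By the last sentence, $v$ is upper semicontinuous on any family that is uniformly bounded on $\im t\geq 1$. We extend $v$ to tuples by taking the minimum over the entries.

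In this paper, an \textbf{inner function} is a meromorphic function $B$ on $\C$ with $|B|\leq1$ on $\HH$ and $|B|=1$ on $\R$. If $B$ is not constant, then $|B|<1$ on $\HH$ and $|B|>1$ on the lower half-plane, and the argument of $B$ increases along $\R$ with derivative $|B'|$. We let $\dens B$ be the density of the measure $|B'(x)|\,dx$. For inner functions $B_1,B_2$, we have $\dens B_1B_2\leq\dens B_1+\dens B_2$ and
\begin{equation}\label{eq:innerproduct}
\max(1,|B_1|)\max(1,|B_2|)\ =\ \max(1,|B_1B_2|).
\end{equation}
We also use Nevanlinna's proximity function $\mathrm{m}(r,g)$, counting function $N(r,g=a)$, and characteristic $T(r,g)$.

\begin{fact}[{\cite[Chapter~1]{Ha64}}]\label{fact:nevanlinna}
If $g$ is a nonconstant meromorphic function on $\C$, then
\[
\mathrm{m}(r,1/g)\ \leq\ T(r,g)+O(1),\qquad T(r,g)\ =\ \frac1{2\pi}\int_0^{2\pi}N(r,g=e^{i\theta})\,d\theta+O(1).
\]
\end{fact}

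\subsection{Background on expanding horocycles}
For $x\in\R$ and $y>0$, let $b(x,y)$ be the map $\tau\mapsto x+y\tau$. These maps form a subgroup $\Aff$ of $\PSL_2(\R)$, and we call the $b(x,1)$ \textbf{translations}. A \textbf{scaling space} is a Polish space $X$ with a continuous right action of $\Aff$, an invariant Borel probability measure $\mu$ with support $X$, and a point $\xi_0\in X$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} the translations act ergodically on $(X,\mu)$;
\item\label{S2} for each absolutely continuous probability measure on $\R$, its image under $x\mapsto\xi_0b(x,y)$ converges weakly to $\mu$ as $y\to0$.
\end{enumerate}
The group $\Aff$ lifts uniquely to any connected finite cover of $\PSL_2(\R)$. All our scaling spaces come from the next fact.

\begin{fact}[Ratner, Shah]\label{fact:ratnershah}
Let $L$ be a connected Lie group, let $\Lambda$ be a lattice in $L$, and let $G$ be a Lie subgroup of $L$ that is a connected finite cover of $\PSL_2(\R)$. Let $\xi_0\in\Lambda\backslash L$ and let $X$ be the closure of $\xi_0G$. Then $X$ carries a $G$-invariant probability measure $\mu$ that makes $(X,\mu,\xi_0)$ a scaling space.
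\end{fact}

Indeed, by Ratner's theorem~\cite{Ra91}, $X$ is the orbit of a closed connected subgroup $L'\supseteq G$ and carries an $L'$-invariant probability measure on which $G$ acts ergodically. Any vector in a unitary representation of $G$ that is fixed by the translations is fixed by $G$~\cite{Mo80}, which gives~\ref{S1}. Condition~\ref{S2} is~\cite[Theorem~1.4]{Sh96}, applied to $L'$. That theorem is stated for the powers of one element, that is, for $y=2^{-k}$. The general case follows since $\mu$ is invariant under the compact set $\{b(0,y):1/2\leq y\leq1\}$.

%------------------------------------------------------------------------------%
\section{Forms on a scaling space}\label{sec:forms}
%------------------------------------------------------------------------------%
Let $(X,\mu,\xi_0)$ be a scaling space and let $w\geq0$. A \textbf{form of weight $w$ on $X$} is a function $F$ on $\HH$ for which there is a bounded continuous $\Psi\colon X\to\C$ such that the function
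\[
F^\xi(x+iy)\ \coloneqq\ y^{-w}\Psi\big(\xi b(x,y)\big)
\]
is holomorphic on $\HH$ for each $\xi\in X$, and $F=F^{\xi_0}$. The orbit of $\xi_0$ is dense by~\ref{S2}, so $F$ and $w$ determine $\Psi$. The map $(\xi,t)\mapsto F^\xi(t)$ is continuous, and
\begin{equation}\label{eq:covariance}
|F^\xi(t)|\ \leq\ (\im t)^{-w}\sup|\Psi|,\qquad F^{\xi b(x,y)}(t)\ =\ y^wF^\xi(x+yt).
\end{equation}
In particular, $F^\xi\in\cO$. The forms of a given weight make up a vector space, constants are forms of weight $0$, and a product of forms of weights $w_1$ and $w_2$ is a form of weight $w_1+w_2$.

\begin{lemma}\label{lem:derivative}
If $F$ is a form of weight $w$ on $X$, then $F'$ is a form of weight $w+1$ on $X$.
\end{lemma}
\begin{proof}
The function $\Psi_1(\xi)\coloneqq(F^\xi)'(i)$ is bounded and continuous by Cauchy's formula. Differentiating the identity in~\eqref{eq:covariance} gives $\Psi_1(\xi b(x,y))=y^{w+1}(F^\xi)'(x+iy)$.
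\end{proof}

\begin{proposition}\label{prop:cuspforms}
Any finitely many cusp forms $F_1,\ldots,F_s$ are forms on a common scaling space.
\end{proposition}
\begin{proof}
Take one integer $e$ that witnesses the definition for all $F_j$. Let $G$ be the group of pairs $g=(\bar g,\delta)$ where $\bar g\in\PSL_2(\R)$ and $\delta$ is holomorphic on $\HH$ with $\delta^e=\bar g'$. This is a connected $e$-fold cover of $\PSL_2(\R)$, and the lift of $b(x,y)$ has $\delta=y^{1/e}$. If $F_j$ has weight $w_j$, we set $F_j|g\coloneqq\delta^{ew_j}\cdot(F_j\circ\bar g)$. If $\bar g$ lies in the lattice attached to $F_j$, then $F_j|g$ is $F_j$ times an $e$th root of unity. Hence $F_j$ is fixed by a lattice $\Lambda_j$ of $G$. The function $\Psi_j(\Lambda_jg)\coloneqq(F_j|g)(i)$ is continuous. It is bounded, since its absolute value is $(\im\bar gi)^{w_j}|F_j(\bar gi)|$, and
\[
y^{-w_j}\Psi_j\big(\Lambda_jgb(x,y)\big)\ =\ (F_j|g)(x+iy)
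\]
is holomorphic. Now apply Fact~\ref{fact:ratnershah} to $L\coloneqq G^s$, the lattice $\Lambda_1\times\cdots\times\Lambda_s$, the diagonal copy of $G$, and the identity coset, and compose $\Psi_j$ with the $j$th projection.
\end{proof}

\begin{example}\label{ex:siegel}
Let $F$ be a Siegel cusp form of genus $g$ and classical weight $k$. Let $S_0,S_1$ be real symmetric $g\times g$ matrices with $S_1$ positive definite. Then $\tau\mapsto F(S_0+\tau S_1)$ is a form of weight $gk/2$ on a scaling space. To see this, use the lift of $F$ to a bounded function on $\Sp_{2g}(\Z)\backslash\Sp_{2g}(\R)$. Embed $\SL_2(\R)$ in $\Sp_{2g}(\R)$ by scalar blocks, and take for $\xi_0$ the coset of the map $Z\mapsto S_0+S_1^{1/2}ZS_1^{1/2}$. The results of Section~\ref{sec:main} thus apply to these functions as well.
\end{example}

A tuple of forms is \textbf{free} if, for each $w$, its entries of weight $w$ are linearly independent over $\C$. The next lemma is the way in which natural boundaries enter our argument.

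\begin{lemma}\label{lem:independence}
Let $(\phi_1,\ldots,\phi_m)$ be a free tuple of forms on $X$. For almost all $\xi$, the functions $\phi_1^\xi,\ldots,\phi_m^\xi$ are linearly independent over the field of meromorphic functions on $\C$.
\end{lemma}
\begin{proof}
Let $w_i$ be the weight of $\phi_i$. Let $\Omega$ be the set of $\xi$ such that, for each $w$, the $\phi_i^\xi$ with $w_i=w$ are linearly independent over $\C$. This set is open, contains $\xi_0$, and is $\Aff$-invariant by~\eqref{eq:covariance}. As $\mu$ has full support, $\Omega$ is conull by~\ref{S1}. Call $\xi$ \emph{recurrent} if $\xi b(0,y_j)\to\xi$ for some sequence $y_j\to0$. By Poincar\'e recurrence and Fubini's theorem, almost every $\xi\in\Omega$ has the property that $\xi b(x,1)$ is recurrent for almost all $x\in\R$.

Fix such a $\xi$ and suppose that $\sum_ia_i\phi_i^\xi=0$, where the $a_i$ are meromorphic on $\C$ and not all zero. Let $w\coloneqq\max\{w_i:a_i\neq0\}$. Take $x\in\R$ such that $\xi_1\coloneqq\xi b(x,1)$ is recurrent and no nonzero $a_i$ has a zero or a pole at $x$. For $y>0$, we have $\xi_1b(0,y)=\xi b(x,y)$, so~\eqref{eq:covariance} gives
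\[
\sum_{a_i\neq0}a_i(x+yt)\,y^{w-w_i}\phi_i^{\xi_1b(0,y)}(t)\ =\ 0.
\]
Letting $y\to0$ along a sequence that witnesses recurrence, we get $\sum_{w_i=w}a_i(x)\phi_i^{\xi_1}=0$. This contradicts $\xi_1\in\Omega$.
\end{proof}

%------------------------------------------------------------------------------%
\section{Approximation on the half-plane}\label{sec:halfplane}
%------------------------------------------------------------------------------%
\subsection{Heights}
A tuple $u$ of meromorphic functions on $\C$ has \textbf{height at most $\rho$} if there are a constant $C$ and an inner function $B$ with
\[
\dens B\ \leq\ \rho,\qquad\|u\|\ \leq\ C\max(1,|B|)\ \text{ on }\C.
\]
Such a tuple is bounded on $\HH$, so its entries lie in $\cO$. These tuples play the role of polynomials of degree at most $\rho$. We identify elements of exterior powers with their tuples of coordinates. By~\eqref{eq:innerproduct}, if $u_1,\ldots,u_s$ are $m$-tuples of height at most $\rho_1,\ldots,\rho_s$, then $u_1\wedge\cdots\wedge u_s$ has height at most $\rho_1+\cdots+\rho_s$. We have the following Liouville inequality.

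\begin{lemma}\label{lem:liouville}
If $u\neq0$ has height at most $\rho$, then $v(u)\leq\rho$.
\end{lemma}
\begin{proof}
Take $C$ and $B$ as above, and let $g$ be a nonzero entry of $u$. If $g$ is constant, then $v(u)=0$, so assume that it is not. Then $B$ is not constant either. The poles of $g$ are poles of $B$ of at least the same order, so $T(r,g)\leq T(r,B)+O(1)$. The values of modulus $1$ are taken by $B$ only on $\R$, so Fact~\ref{fact:nevanlinna} gives
\[
T(r,B)\ =\ \int_0^r\Big(\frac1{2\pi}\int_{-l}^l|B'(x)|\,dx\Big)\frac{dl}{l}+O(1)\ \leq\ \frac{\rho r}{\pi}+o(r).
\]
On the other hand, $g(t)=O(e^{-v(g)\im t})$ on $\HH$ by Fact~\ref{fact:valuation}, so $\mathrm{m}(r,1/g)\geq v(g)r/\pi-O(1)$. Another application of Fact~\ref{fact:nevanlinna} yields $v(g)\leq\rho$.
\end{proof}

\begin{lemma}\label{lem:limit}
For each $k$, let $B_k$ be a nonconstant inner function, and let $u_k$ be an $m$-tuple of meromorphic functions on $\C$ with $\|u_k\|\leq\max(1,|B_k|)$ on $\C$ and $\|u_k\|=1$ on $\R$. Suppose that $u_k\to u$ in $\cS$ and $|B_k'(x)|\,dx\to\nu$ in $\cN$, where $\dens\nu\leq\rho$. Then $u$ is nonzero and extends to a tuple of height at most $\rho$.
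\end{lemma}
\begin{proof}
The solutions of $B_k^3=1$ are real. Their number in a compact interval $J$ is at most $1+\frac3{2\pi}\int_J|B_k'|$, which is bounded in $k$. After passing to a subsequence, we have a closed discrete set $Z\subseteq\R$ such that each compact subset of $\C\setminus Z$ contains no solution for large $k$. By Montel's theorem, we may assume that $B_k$ converges spherically and locally uniformly on $\C\setminus Z$ to a meromorphic function $B$. Then $|B|\leq1$ on $\HH$ and $|B|=1$ on $\R\setminus Z$, and Fatou's lemma gives $\int_J|B'|\leq\nu(J)$ for each compact interval $J$. If $B$ is not constant, it follows that $B^3=1$ has only finitely many solutions near each point of $Z$, so $B$ has no essential singularity there by Picard's theorem. In either case, $B$ is an inner function with $\dens B\leq\rho$.

Let $Z'$ be the union of $Z$ and the set of poles of $B$. On each compact subset of the connected set $\C\setminus Z'$, the $u_k$ are eventually uniformly bounded. By Vitali's theorem, they converge on $\C\setminus Z'$ to an extension of $u$. This extension satisfies $\|u\|\leq\max(1,|B|)$, so it is meromorphic on $\C$. It is nonzero, as $\|u\|=1$ on $\R\setminus Z$.
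\end{proof}

\subsection{Approximations at all scales}
Let $\phi\in\cO^m$ and let $\delta>0$. A nonzero $m$-tuple $u$ is a \textbf{$\delta$-approximation to $\phi$ of order $a$} if
\[
0\ <\ a\ =\ v(u\cdot\phi)-v(u)\ <\ \infty
\]
and $u$ has height at most $v(u)+\delta a$. The next lemma is an analogue of Nesterenko's criterion~\cite{Ne85}, and the proof follows his induction on dimension.

\begin{lemma}\label{lem:criterion}
If $\delta<1/m$, then the orders of the $\delta$-approximations to $\phi$ are not dense in $(0,\infty)$.
\end{lemma}
\begin{proof}
Suppose that they are dense, and fix $\delta'$ with $\delta<\delta'<1/m$. Let $\iota$ denote contraction with $\phi$ on the exterior algebra of $\cO^m$, so
\[
\iota(u\wedge\omega)\ =\ (u\cdot\phi)\,\omega-u\wedge\iota\omega.
\]
For nonzero $\omega$, set $d(\omega)\coloneqq v(\iota\omega)-v(\omega)$. We claim that for $s=1,\ldots,m$, there are nonzero $\omega=u_1\wedge\cdots\wedge u_s$ with $d(\omega)$ finite and arbitrarily large, where $u_j$ has height at most $\rho_j$ and
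\[
h(\omega)\ \coloneqq\ \rho_1+\cdots+\rho_s-v(\omega)\ \leq\ s\delta'd(\omega).
\]
For $s=m$ this is absurd, since then the coordinates of $\iota\omega$ are $\pm\det(u_1,\ldots,u_m)\phi_i$, and so $d(\omega)=v(\phi)$.

The case $s=1$ holds by assumption. Let $\omega$ be as in the claim, with $s<m$ and $d\coloneqq d(\omega)>0$. Take a $\delta$-approximation $u$ of order $a$, with $d/2\leq a<d$ and $a$ so close to $d$ that
\[
s\delta'd+\delta a\ \leq\ (s+1)\delta'a.
\]
Set $\omega'\coloneqq u\wedge\omega$, and attach to $u$ the height bound $v(u)+\delta a$. We have
\[
v\big((u\cdot\phi)\,\omega\big)\ =\ v(u)+v(\omega)+a\ <\ v(u)+v(\omega)+d\ \leq\ v(u\wedge\iota\omega).
\]
Thus $v(\iota\omega')=v(u)+v(\omega)+a$, and in particular $\omega'\neq0$. Let $e\coloneqq v(\omega')-v(u)-v(\omega)\geq0$. Then
\[
d(\omega')\ =\ a-e,\qquad h(\omega')\ =\ h(\omega)+\delta a-e\ \leq\ (s+1)\delta'a-e.
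\]
Since $(s+1)\delta'<1$, this gives $h(\omega')\leq(s+1)\delta'd(\omega')$. Lemma~\ref{lem:liouville} gives $h(\omega')\geq0$, so $e\leq m\delta'a$ and $d(\omega')\geq(1-m\delta')d/2$. Hence $d(\omega')$ can be made arbitrarily large, which proves the claim.
\end{proof}

\subsection{The gap principle}
Let $(X,\mu,\xi_0)$ be a scaling space and let $\phi=(\phi_1,\ldots,\phi_m)$ be a free tuple of forms on $X$, of weights $w_1,\ldots,w_m$. We now show that approximations at one scale are enough for a contradiction, provided that they exist for a set of $\xi$ of positive measure.

\begin{proposition}\label{prop:gap}
Let $\rho>0$ and $\kappa>m\rho$. Let $W\subseteq\cS\times X$ be a Borel set such that for each $(u,\xi)\in W$, the tuple $u$ is nonzero, extends to a tuple of height at most $\rho$, and satisfies $v(u\cdot\phi^\xi)\geq\kappa$. Then the projection of $W$ to $X$ is null.
\end{proposition}
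\begin{proof}
The subsets of $X$ that occur below are analytic, hence measurable. Suppose that the projection of $W$ is not null. By Lemma~\ref{lem:independence}, we may shrink $W$ so that $u\cdot\phi^\xi\neq0$ for all $(u,\xi)\in W$. The function
\[
a(u,\xi)\ \coloneqq\ v(u\cdot\phi^\xi)-v(u)
\]
on $W$ is then finite, and it is Borel by the remark after Fact~\ref{fact:valuation}. It is positive, as $v(u)\leq\rho<\kappa$ by Lemma~\ref{lem:liouville}. Set $\delta\coloneqq\rho/\kappa<1/m$. For $(u,\xi)\in W$, we have
\[
v(u)+\delta a(u,\xi)\ \geq\ \delta\kappa+(1-\delta)v(u)\ \geq\ \rho,
\]
so $u$ is a $\delta$-approximation to $\phi^\xi$ of order $a(u,\xi)$.

Let $\eta>0$ be rational. Countably many intervals $[A,(1+\eta)A]$ cover $(0,\infty)$, so there is $A_\eta>0$ such that the set
\[
W_\eta\ \coloneqq\ \big\{(u,\xi)\in W:A_\eta\leq a(u,\xi)\leq(1+\eta)A_\eta\big\}
\]
has a projection of positive measure. By~\ref{S1}, the union $X_\eta$ of all translates of this projection is conull. As $\mu$ is $\Aff$-invariant, we can fix $\xi\in X$ such that $\xi b(0,y)\in X_\eta$ for all positive rationals $\eta$ and $y$.

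Given such $\eta$ and $y$, there are $x\in\R$ and $u\in\cS$ with $(u,\xi b(x,y))\in W_\eta$. Set
\[
\hat u_i(t)\ \coloneqq\ y^{w_i}u_i\Big(\frac{t-x}{y}\Big),\qquad\text{so that}\qquad(\hat u\cdot\phi^\xi)(t)\ =\ \big(u\cdot\phi^{\xi b(x,y)}\big)\Big(\frac{t-x}{y}\Big)
\]
by~\eqref{eq:covariance}. The substitution $t\mapsto(t-x)/y$ divides valuations and densities by $y$, and the constant factors $y^{w_i}$ affect neither valuations nor heights. Thus $\hat u$ is a $\delta$-approximation to $\phi^\xi$ whose order lies in $[A_\eta/y,(1+\eta)A_\eta/y]$. Every open subinterval of $(0,\infty)$ contains an interval of this form, which contradicts Lemma~\ref{lem:criterion}.
\end{proof}

%------------------------------------------------------------------------------%
\section{A subspace theorem for forms}\label{sec:main}
%------------------------------------------------------------------------------%
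In this section, $(X,\mu,\xi_0)$ is a scaling space, and $z$ is one of the two maps
\[
z\ =\ e^{2\pi i\tau},\qquad z\ =\ \frac{\tau-i}{\tau+i}
\]
from $\HH$ to $\D$. In the first case, we consider only forms of period $1$. These are bounded as $\im\tau\to\infty$, so in both cases our forms are holomorphic functions of $z\in\D$. In both cases we have $\im\tau\geq(1-|z|)/2\pi$. We also have $z=e^{is}$ for $\tau=\tau(s)$, where $\tau(s)\coloneqq s/2\pi$ or $\tau(s)\coloneqq-\cot(s/2)$, respectively. The function $\tau(s)$ is holomorphic near the interval $(0,2\pi)$, on which it is real with positive derivative.

Let $\cA_X$ be the field of meromorphic functions on $\D$ generated over $\C(z)$ by these forms. It is closed under $d/dz$ by Lemma~\ref{lem:derivative}. The count of zeros will follow from a lower bound for linear forms.

\begin{theorem}\label{thm:lowerbound}
Let $f=(f_1,\ldots,f_m)\in\cA_X^m$ be linearly independent over $\C(z)$, let $0<r<1$, and let $\epsilon>0$. Then for all sufficiently large $n$ and all nonzero $p\in\C[z]^m$ of degree at most $n$, we have
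\[
M_r(p\cdot f)\ \geq\ r^{(m+\epsilon)n}M_1(p).
\]
\end{theorem}

\subsection{A normal form}
We say that $f$ is \textbf{reduced} if there are finitely many forms $F_\alpha$ of weights $w_\alpha$, polynomials $c_{i\alpha}\in\C[z]$, and numbers $w_1,\ldots,w_m\geq0$ such that
\[
f_i\ =\ \sum_{w_\alpha\leq w_i}c_{i\alpha}F_\alpha,
\]
and such that for all but finitely many $\zeta\in\T$, the \textbf{leading forms} $\sum_{w_\alpha=w_i}c_{i\alpha}(\zeta)F_\alpha$, for $i=1,\ldots,m$, make up a free tuple.

\begin{lemma}\label{lem:reduced}
It suffices to prove Theorem~\ref{thm:lowerbound} for reduced $f$.
\end{lemma}
\begin{proof}
After multiplying $f$ by a common denominator, we can write $f_i=\sum_\alpha c_{i\alpha}F_\alpha$, where $c_{i\alpha}\in\C[z]$ and the $F_\alpha$ are a free tuple of forms, listed in order of nonincreasing weight. The matrix $(c_{i\alpha})$ has rank $m$. Bring it into row echelon form over $\C(z)$ and clear denominators. Let $w_i$ be the weight of the form in the pivot column of row $i$. The resulting tuple $\tilde f$ is reduced, since its leading forms are free at each $\zeta$ where no pivot vanishes.

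The original tuple is $f=gA\tilde f$, with $g\in\cA_X^\times$ and $A$ a polynomial matrix of nonzero determinant. Given $p$, set $\tilde p\coloneqq A^{\top}p$. Then $M_r(p\cdot f)=M_r(g)M_r(\tilde p\cdot\tilde f)$ and $\deg\tilde p\leq\deg p+O(1)$. Also $M_1(p)=O(M_1(\tilde p))$, because $\log\|A^{-1}\|$ is integrable on $\T$. So the theorem for $\tilde f$ and $\epsilon/2$ implies the theorem for $f$ and $\epsilon$.
\end{proof}

\begin{assumption}
Until the end of the proof of Theorem~\ref{thm:lowerbound}, $f$ is reduced, and $n$ ranges over an infinite set of positive integers for which $re^{1/n}<1$ and there is a nonzero $p\in\C[z]^m$ of degree at most $n$ with $M_r(p\cdot f)<r^{(m+\epsilon)n}M_1(p)$.
\end{assumption}

Set $f^{[n]}\coloneqq(n^{-w_1}f_1,\ldots,n^{-w_m}f_m)$. By~\eqref{eq:covariance} and the lower bound on $\im\tau$, there is $C_0\geq1$, independent of $n$, with
\begin{equation}\label{eq:bounded}
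\|f^{[n]}(z)\|\ \leq\ C_0\quad\text{for }|z|\leq e^{-1/n}.
\end{equation}
The Green function of $\D$ satisfies
\begin{equation}\label{eq:green}
g_\D(z,\zeta)\ =\ -\frac12\log\Big(1-\frac{(1-|z|^2)(1-|\zeta|^2)}{|1-\bar\zeta z|^2}\Big)\ \geq\ \frac{(1-|z|^2)(1-|\zeta|^2)}{2|1-\bar\zeta z|^2}.
\end{equation}

\begin{lemma}\label{lem:normalize}
For each $n$, there are a tuple $U_n\in\C(z)^m$, a nonconstant Blaschke product $\Theta_n$ of degree at most $n+1$, and a positive measure $\sigma_n$ of mass $m+\epsilon$ on the circle $|\zeta|=re^{1/n}$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{normalize1} $\|U_n\|=1$ on $\T$ and $\|U_n\|\leq\max(1,|\Theta_n|)$ on $\C$;
\item\label{normalize2} $\big|U_n(z)\cdot f^{[n]}(z)\big|\leq C_0\exp\big({-n}\int g_\D(e^{1/n}z,\zeta)\,d\sigma_n(\zeta)\big)$ for $|z|<e^{-1/n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $p$ as in the assumption and set $P\coloneqq(n^{w_1}p_1,\ldots,n^{w_m}p_m)$, so $P\cdot f^{[n]}=p\cdot f$. By the Fej\'er--Riesz theorem, there is a polynomial $Q$ of degree at most $n$ with no zeros in $\D$ and with $|Q|=\|P\|$ on $\T$. Then $M_r(Q)=|Q(0)|=M_1(P)\geq M_1(p)$. Set
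\[
Q^*(z)\ \coloneqq\ z^{n+1}\overline{Q(1/\bar z)},\qquad U_n\ \coloneqq\ P/Q,\qquad\Theta_n\ \coloneqq\ Q^*/Q.
\]
Then $\Theta_n$ is a Blaschke product of degree at most $n+1$ that vanishes at $0$. The tuples $P/Q$ and $P/Q^*$ have norm $1$ on $\T$, after removing singularities. The first is holomorphic for $|z|\leq1$, and the second is holomorphic for $|z|\geq1$, including at $\infty$. The maximum principle gives~\ref{normalize1}.

For~\ref{normalize2}, consider the function
\[
H(z)\ \coloneqq\ \log C_0-\log\big|(U_n\cdot f^{[n]})(e^{-1/n}z)\big|
\]
on $\overline\D$. It is superharmonic, and by~\eqref{eq:bounded} it is a continuous map to $[0,\infty]$. Set $r_n\coloneqq re^{1/n}$. The mean of $H$ on the circle $|z|=r_n$ is
\[
\log C_0+\log M_r(Q)-\log M_r(p\cdot f)\ >\ (m+\epsilon)n\log(1/r_n).
\]
Take $c>0$ such that $H_c\coloneqq\min(H,c)$ has mean exactly $(m+\epsilon)n\log(1/r_n)$ on this circle. Let $V$ be the continuous function on $\overline\D$ that equals $H_c$ on this circle, vanishes on $\T$, and is harmonic elsewhere. Then $V\leq H_c$ by the minimum principle. As equality holds on the circle, $V$ is superharmonic. Since $V$ vanishes on $\T$, it is the Green potential of a positive measure $n\sigma_n$ on $|\zeta|=r_n$. For $|\zeta|=r_n$, the mean of $g_\D(\,\cdot\,,\zeta)$ on this circle is $\log(1/r_n)$, so $\sigma_n$ has mass $m+\epsilon$. Now~\ref{normalize2} is the inequality $V\leq H$.
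\end{proof}

\subsection{Magnification at the boundary}
\begin{proof}[Proof of Theorem~\ref{thm:lowerbound}]
We construct a set $W$ that contradicts Proposition~\ref{prop:gap}. First, we choose a boundary point. Let $\beta_n(\theta)\coloneqq|\Theta_n'(e^{i\theta})|/n$, so $\int_0^{2\pi}\beta_n\leq2\pi(n+1)/n$. After passing to a subsequence, the measures $\beta_n\,d\theta$ on $\R/2\pi\Z$ converge weakly to a measure $\beta$ of mass at most $2\pi$, and the $\sigma_n$ converge weakly to a measure $\sigma$ of mass $m+\epsilon$ on $|\zeta|=r$. The derivative $\beta'(\theta)$ exists almost everywhere and has mean at most $1$, while the function
\[
\kappa(\theta)\ \coloneqq\ \int\frac{1-|\zeta|^2}{|e^{i\theta}-\zeta|^2}\,d\sigma(\zeta)
\]
has mean $m+\epsilon$. So $\kappa(\theta)>m\beta'(\theta)$ on a set of positive measure. Take $\theta_0\in(0,2\pi)$ in this set such that the leading forms of $f$ at $e^{i\theta_0}$ are free. Set $\kappa\coloneqq\kappa(\theta_0)$ and $\gamma\coloneqq\tau'(\theta_0)>0$, and take $\rho>\beta'(\theta_0)$ with $\kappa>m\rho$. The forms
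\[
\phi_i\ \coloneqq\ \gamma^{-w_i}\sum_{w_\alpha=w_i}c_{i\alpha}(e^{i\theta_0})F_\alpha\qquad(i=1,\ldots,m)
\]
make up a free tuple $\phi$.

Next, we define a limit law. Let $I_k\coloneqq[\theta_0-1/k,\theta_0+1/k]$, where $k$ is large enough that $I_k\subseteq(0,2\pi)$ and $\beta(I_k)<\rho|I_k|$. For $\theta\in I_k$ and a given $n$, set
\begin{align*}
u_\theta(t)\ &\coloneqq\ U_n\big(e^{i(\theta+t/n)}\big),&B_\theta(t)\ &\coloneqq\ \Theta_n\big(e^{i(\theta+t/n)}\big),\\
\nu_\theta\ &\coloneqq\ |B_\theta'(x)|\,dx\ =\ \beta_n(\theta+x/n)\,dx,&\xi_\theta\ &\coloneqq\ \xi_0b\big(\tau(\theta),\gamma/n\big).
\end{align*}
Let $\theta$ be uniformly distributed on $I_k$. We choose $n=n_k\geq k^2$ so large that:
\begin{enumerate}[label=(\alph*)]
\item\label{choice1} the integral of $\beta_n$ over $I_k+[-n^{-1/2},n^{-1/2}]$ is at most $\rho|I_k|$;
\item\label{choice2} the law of $\xi_\theta$ is within $1/k$ of $\mu$ in the Prokhorov metric.
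\end{enumerate}
The first is possible by weak convergence, as the bound $\beta(I_k)<\rho|I_k|$ persists on a closed neighborhood of $I_k$. The second is possible by~\ref{S2}. Let $\bP_k$ be the law of $(u_\theta,\nu_\theta,\xi_\theta)$ on $\cS\times\cN\times X$. By~\ref{choice1} and Fubini's theorem,
\begin{equation}\label{eq:intensity}
\int\nu([-l,l])\,d\bP_k\ \leq\ 2\rho l\quad\text{whenever }l\leq n_k^{1/2}.
\end{equation}
Together with~\ref{choice2} and the compactness of $\cS$, this shows that the sequence $(\bP_k)$ is tight. Let $\bP$ be a subsequential limit. Its marginal on $X$ is $\mu$. Translating $\nu_\theta$ by $x$ amounts to translating $\theta$ by $x/n_k$, and $n_k|I_k|\to\infty$, so the marginal of $\bP$ on $\cN$ is translation invariant. By~\eqref{eq:intensity}, this stationary random measure has intensity at most $\rho$. Birkhoff's ergodic theorem gives $\int\dens\nu\,d\bP\leq\rho$, so the event $\dens\nu\leq\rho$ has positive probability. Take a compact subset of this event that has positive probability and is contained in the support of $\bP$, and let $W$ be its projection to $\cS\times X$. Then $W$ is compact, and its projection to $X$ has positive $\mu$-measure.

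It remains to check the hypotheses of Proposition~\ref{prop:gap}. Let $(u,\xi)\in W$, and take $\nu$ with $\dens\nu\leq\rho$ such that $(u,\nu,\xi)$ is in the support of $\bP$. Along a subsequence of $k$, there are $\theta=\theta_k\in I_k$ with $(u_\theta,\nu_\theta,\xi_\theta)\to(u,\nu,\xi)$, where $n=n_k$. By Lemmas~\ref{lem:normalize}\ref{normalize1} and~\ref{lem:limit}, $u$ is nonzero and extends to a tuple of height at most $\rho$.

Fix $t$ with $\im t>1$, and set $z_k\coloneqq e^{i(\theta_k+t/n)}$, so $z_k\to e^{i\theta_0}$. We have $\tau(\theta_k+t/n)=\tau(\theta_k)+(\gamma/n)t_k$ with $t_k\to t$. By~\eqref{eq:covariance}, the value of $F_\alpha$ at the point $z_k$ is $(n/\gamma)^{w_\alpha}F_\alpha^{\xi_{\theta_k}}(t_k)$. Hence $f^{[n]}(z_k)\to\phi^\xi(t)$, and so
\[
U_n(z_k)\cdot f^{[n]}(z_k)\ \longrightarrow\ u(t)\cdot\phi^\xi(t).
\]
Moreover, $n(1-|e^{1/n}z_k|^2)/2\to\im t-1$, so~\eqref{eq:green} gives
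\[
\liminf_{k\to\infty}\ n\int g_\D(e^{1/n}z_k,\zeta)\,d\sigma_n(\zeta)\ \geq\ \kappa(\im t-1).
\]
By Lemma~\ref{lem:normalize}\ref{normalize2}, we conclude that $|u(t)\cdot\phi^\xi(t)|\leq C_0e^{-\kappa(\im t-1)}$. Thus $v(u\cdot\phi^\xi)\geq\kappa$, and Proposition~\ref{prop:gap} gives the desired contradiction.
\end{proof}

\subsection{Consequences}
\begin{corollary}\label{cor:zeros}
Let $f\in\cA_X^m$ be linearly independent over $\C(z)$, let $K\subseteq\D$ be compact, and let $\epsilon>0$. Then there is $C$ such that for each nonzero $p\in\C[z]^m$, the function $p\cdot f$ has at most $(m+\epsilon)\deg p+C$ zeros in $K$, counted with multiplicity.
\end{corollary}
\begin{proof}
Multiplying by a common denominator, we may assume that $f$ is holomorphic on $\D$. Take $r<1$ such that $|z|<r$ on $K$, and take $s\in(r,1)$ with $(m+\epsilon/2)\log(1/r)\leq(m+\epsilon)\log(s/r)$. Suppose that $\deg p\leq n$ and that $p\cdot f$ has $N$ zeros in $K$. For large $n$, Jensen's formula and Theorem~\ref{thm:lowerbound} give
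\[
(s/r)^Nr^{(m+\epsilon/2)n}M_1(p)\ \leq\ (s/r)^NM_r(p\cdot f)\ \leq\ M_s(p\cdot f)\ \leq\ M_s(f)M_1(p).
\]
Hence $N\leq(m+\epsilon)n+O(1)$. The remaining degrees are absorbed into $C$.
\end{proof}

\begin{corollary}\label{cor:automorphic}
The conclusion of Corollary~\ref{cor:zeros} holds for tuples from $\cA_q$, with $z=q$. It also holds for tuples from $\cA_\tau$, with $z=\tau$ and with $\HH$ in place of $\D$.
\end{corollary}
\begin{proof}
Only finitely many cusp forms are needed to express a given tuple, so by Proposition~\ref{prop:cuspforms} and Lemma~\ref{lem:derivative}, the tuple lies in some $\cA_X$. For $\cA_\tau$, we use the coordinate $z=(\tau-i)/(\tau+i)$. Then $\C(z)=\C(\tau)$, and multiplication by $(1-z)^n$ turns a polynomial of degree at most $n$ in $\tau$ into one of degree at most $n$ in $z$, without changing the zeros in $\HH$.
\end{proof}

The series $E_2$, $E_4$, $E_6$ lie in the differential field generated by the discriminant $\Delta$ and the cusp forms $E_4\Delta$ and $E_6\Delta$. Applying the last corollary to their monomials answers the question from the introduction.

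\begin{corollary}
Let $d\geq1$ and $\epsilon>0$. For all sufficiently large $n$, every nonzero polynomial $A(q,X_1,X_2,X_3)$ of degree at most $n$ in $q$ and at most $d$ in each $X_i$ satisfies
\[
\ord A(q,E_2,E_4,E_6)\ \leq\ \big((d+1)^3+\epsilon\big)n.
\]
\end{corollary}

\begin{remark}
The growth bound in~\eqref{eq:covariance} is not enough for these results. The series $u=\sum_{k\geq0}3^kq^{3^k}$ is $O(1/\im\tau)$, but its partial sums show that $(1,u)$ is not asymptotically normal. This function is self-similar only under a discrete group of dilations, whereas Proposition~\ref{prop:gap} uses a dense set of scales.
\end{remark}

%------------------------------------------------------------------------------%
\section{Arbitrary differential equations}\label{sec:general}
%------------------------------------------------------------------------------%
In this section, all series are formal and the derivation is $d/dz$. We let $Y=(Y_1,\ldots,Y_m)$ and $Z=(Z_1,\ldots,Z_m)$ be tuples of differential indeterminates.

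\begin{lemma}\label{lem:growth}
Let $S\subseteq\C((z))$ be a finite set of differentially algebraic series. For $d\geq1$, let $S_d$ be the $\C$-span of all products of $d$ factors $a^{(j)}$ with $a\in S$ and $j<d$. Then $\dim S_d$ is bounded by a polynomial in $d$.
\end{lemma}
\begin{proof}
The differential field generated by $S$ over $\C$ is finitely generated as a field. Take generators that include $S$, and adjoin the inverse of a common denominator of their derivatives. This yields elements $a_1,\ldots,a_N$ and an integer $e$ such that each $a_i'$ is a polynomial of degree at most $e$ in $a_1,\ldots,a_N$. By induction, $a_i^{(j)}$ is a polynomial of degree at most $1+je$ in these elements. So $S_d$ is contained in the span of the monomials of degree at most $d(1+de)$ in $a_1,\ldots,a_N$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $\ell_1,\ldots,\ell_m$ be linearly independent linear forms in $m$ variables whose coefficients are differentially algebraic series in $\C[[z]]$, and let $\epsilon>0$. Then there are a nonzero differential polynomial $\Phi\in\C\{Y\}$ and a constant $C$ such that $\Phi(p)=0$ for every nonzero $p\in\C[z]^m$ with
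\[
\ord\ell_1(p)+\cdots+\ord\ell_m(p)\ \geq\ (m+\epsilon)\deg p+C.
\]
\end{theorem}
\begin{proof}
Let $A$ be the inverse of the coefficient matrix of $\ell=(\ell_1,\ldots,\ell_m)$, and let $S$ be its set of entries. These are differentially algebraic Laurent series. Let $V_d$ be the space of homogeneous polynomials of degree $d$ over $\C$ in the variables $Y_i^{(j)}$ with $j<d$. For $\Phi\in V_d$, we have
\[
\Phi(AZ)\ =\ \sum_{M}c_M(\Phi)\,M,
\]
where $M$ ranges over the monomials of degree $d$ in the $Z_i^{(j)}$ with $j<d$, and where each $c_M\colon V_d\to S_d$ is $\C$-linear. Let $d_i(M)$ be the degree of $M$ in $Z_i,\ldots,Z_i^{(d-1)}$. Call $M$ \emph{balanced} if $d_i(M)\geq d/(m+\epsilon)$ for all $i$.

By Stirling's formula, the number of monomials with given degrees $d_1,\ldots,d_m$ is
\[
\prod_{i=1}^m\binom{d_i+d-1}{d_i}\ =\ \exp\Big(d\sum_{i=1}^m\psi(d_i/d)+O(\log d)\Big),\qquad\psi(x)\ \coloneqq\ (1+x)\log(1+x)-x\log x.
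\]
The function $\psi$ is continuous and strictly concave on $[0,1]$. Hence $\sum_i\psi(x_i)$ attains its maximum on the simplex $\sum_ix_i=1$ only at $(1/m,\ldots,1/m)$. It follows that there is $c>0$ such that for large $d$, at most $e^{-cd}\dim V_d$ monomials are not balanced. By Lemma~\ref{lem:growth}, we can fix such a $d$ with $e^{-cd}\dim S_d<1$. Then the conditions $c_M(\Phi)=0$, for $M$ not balanced, amount to fewer than $\dim V_d$ linear equations. Let $\Phi\neq0$ be a solution.

For nonzero $p\in\C[z]^m$, we have $p=A\ell(p)$ and $\ord\ell_i(p)\geq0$. Each derivative lowers the order by at most $1$, so
\[
\ord\Phi(p)\ \geq\ \frac{d}{m+\epsilon}\sum_{i=1}^m\ord\ell_i(p)-C_1,
\]
where $C_1$ does not depend on $p$. Take $C>(m+\epsilon)C_1/d$. If $p$ satisfies the inequality in the theorem, then $\ord\Phi(p)>d\deg p$. As $\Phi(p)$ is a polynomial of degree at most $d\deg p$, it is zero.
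\end{proof}

\begin{corollary}\label{cor:roth}
Let $u\in\C[[z]]$ be differentially algebraic and let $\epsilon>0$. Then there is a nonzero differential polynomial in one indeterminate over $\C(z)$ that vanishes at every $r\in\C(z)$ with $\ord(u-r)\geq(2+\epsilon)\deg r$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:general} to $\ell_1\coloneqq Y_1-uY_2$ and $\ell_2\coloneqq Y_2$, with $\epsilon/2$ in place of $\epsilon$. Take $d$ greater than the order of the resulting $\Phi$. Write $\Phi(Z_1Z_2,Z_2)=\sum_M\Phi_M(Z_1)M$, where $M$ ranges over the monomials in $Z_2,\ldots,Z_2^{(d-1)}$. Since $\Phi\neq0$, some $\Phi_M$ is nonzero.

Let $r=P/Q$ be in lowest terms, with $\ord(u-r)\geq(2+\epsilon)\deg r$. If $\deg r$ exceeds a suitable $n_0$, then $(AP,AQ)$ satisfies the inequality in Theorem~\ref{thm:general} for each nonzero $A\in\C[z]$ of degree less than $d$. Thus $\sum_M\Phi_M(r)M(AQ)=0$ for all these $A$. At a point where $Q$ does not vanish, the values of $AQ$ and its first $d-1$ derivatives can be prescribed arbitrarily by the choice of $A$. Hence $\Phi_M(r)=0$ for all $M$. The rational functions of degree at most $n_0$ are zeros of the Wronskian of $1,z,\ldots,z^{n_0},Z_1,zZ_1,\ldots,z^{n_0}Z_1$, which is a nonzero differential polynomial. It remains to multiply this Wronskian by a nonzero $\Phi_M$.
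\end{proof}

\begin{remark}
To solve Kolchin's problem in general, one would have to show that the equation in Corollary~\ref{cor:roth} cannot have rational solutions of unbounded degree that approximate an irrational $u$ with exponent $2+\epsilon$. We do not know how to do this for an arbitrary equation.
\end{remark}

\end{document}
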